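\documentclass{amsart}
\usepackage{amssymb}

\renewcommand{\H}{{\mathbb H}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\G}{{\mathcal G}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Bloch invariants span the Bloch group]{Bloch invariants of hyperbolic
3-manifolds span the Bloch group of the algebraic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Neumann and Yang proved that the Bloch invariant of a hyperbolic 3-manifold
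with invariant trace field in $k$ lies in $\B(k)\otimes\Q$. We prove that these
invariants span $\B(k)\otimes\Q$ for every non-real number field $k\subset\C$
that is stable under complex conjugation. In particular they span
$\B(\overline\Q)\otimes\Q$. We also show that every such $k$ is the invariant
trace field of a closed hyperbolic 3-manifold.

Both results come from a method of closing up convex cocompact Kleinian groups
without deforming them and without enlarging their field of definition.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be an oriented hyperbolic 3-manifold of finite volume, with invariant
trace field $k(M)\subset\C$. Neumann and Yang \cite{NY} attached to $M$ a class
$\beta(M)$ in the Bloch group and proved that it lies in $\B(k(M))\otimes\Q$.
So, for a number field $k\subset\C$, the manifolds with $k(M)\subset k$ span a
subspace of $\B(k)\otimes\Q$. They left open how large this subspace is
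\cite[Section 9]{NY}. We sharpen their inclusion to an equality.

\begin{theorem}\label{span}
Let $k\subset\C$ be a non-real number field with $\overline k=k$. Then
$\B(k)\otimes\Q$ is spanned by the Bloch invariants of closed hyperbolic
$3$-manifolds $M$ with $k(M)\subset k$. In particular, Bloch invariants of
closed hyperbolic $3$-manifolds span $\B(\overline\Q)\otimes\Q$.
\end{theorem}

The second statement follows from the first because every number field lies in
a non-real Galois extension of $\Q$.

Later work on the theorem of Neumann and Yang has refined the inclusion.
Zickert \cite{Z} lifted $2\beta(M)$, for closed $M$, to
$K_3^{\mathrm{ind}}(k(M))$; see also \cite{N}. The converse is Question 2.8 of
Neumann \cite{N}, and its integral form is Conjecture 1.15 of \cite{GTZ}.
Arithmetic manifolds settle the rational form when $k$ has one complex place.
For other fields the evidence we know of is mainly computational
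\cite{NY,GTZ,GH}.

A related conjecture of Neumann, which goes back to a question of Neumann and
Reid, says that every non-real number field and every quaternion algebra over
it arise from a hyperbolic 3-manifold \cite[Conjecture 1]{N}. The fields known
to arise include those with one complex place, the multi-quadratic fields
\cite[Theorem 5.6.4]{MR}, and an infinite family of CM fields \cite{MMT}. Jeon
\cite{J} proved the analogue for surfaces.

For $k$ as in Theorem \ref{span} put $F=k\cap\R$. Let $A_0$ be a quaternion
algebra over $F$, split at the given real place, such that $A=A_0\otimes_Fk$ is
a division algebra. For instance, $A_0$ may be ramified exactly at two primes
that split in $k$.

\begin{theorem}\label{realize}
Every non-real number field $k=\overline k$ is the invariant trace field of a
closed hyperbolic $3$-manifold. The invariant quaternion algebra can be any $A$
as above.
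\end{theorem}

Brooks \cite{B} used circle packings to embed Kleinian groups in lattices after
a small deformation, which gives no control of the field. Our construction
needs no deformation.

\begin{theorem}\label{embed}
Every non-elementary convex cocompact subgroup of $A^*/k^*\subset\PGL(2,\C)$
has a subgroup of finite index that lies in a cocompact lattice contained in
$A^*/k^*$.
\end{theorem}

The proof runs as follows. We work inside an $S$-arithmetic group that is dense
in $\SL(2,\C)$, a setting close to the one proposed in \cite[Section 3]{N}.
Adding reflections cuts any end of a convex cocompact group into ends from a
fixed finite list, at a cost polynomial in the logarithm of the heights involved
(section \ref{necklaces}). Next we close up many copies of a given group, except
for a small proportion of their ends (sections \ref{packings}--\ref{closing}).
For this we glue polyhedra with very short edges, whose faces match almost
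perfectly by equidistribution. The errors are exponentially small, so they
outweigh the polynomial cost. Since the list is finite, linear algebra turns
the approximate solutions into an exact one (section \ref{completion}). In
section \ref{bloch} we change the Bloch invariant by a prescribed amount, by
exchanging one submanifold for another with the same ends.

Several of the ideas are borrowed. Gluing equidistributed pieces and then
correcting the imbalance is the strategy of Kahn and Markovic \cite{KM}.
Averaging polyhedra over Haar measure is the smearing of Gromov and Thurston
\cite{T}. Section \ref{packings} is a quantitative form of Brooks's argument,
in the manner of Rodin--Sullivan \cite{RS} and He \cite{He}, and it uses the
contraction of Poincar\'e series studied by McMullen \cite{Mc}.

We do not prove Neumann's conjectures in full. The reflections require
$\overline k=k$. For other fields we obtain $\B(k)\otimes\Q$ only from manifolds
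with invariant trace field in the compositum $k\overline k$. We also pass
freely to finite covers, so the integral form of Theorem \ref{span} remains
open.

\section{Preliminaries}

\subsection{Arithmetic groups and standard discs}
Identify $A_0\otimes_F\R$ with $M_2(\R)$. Then $A\subset M_2(\C)$ is preserved by
complex conjugation $c$ of matrix entries. Put $\G=A^*/k^*$. The group
$\widehat\G=\G\rtimes\langle c\rangle$ of $F$-automorphisms of $A$ acts on
$\H^3$, with $c$ acting as a reflection.

A \emph{disc} is a closed round disc in the sphere at infinity. A disc $D$
determines a plane, a half-space and a reflection $r_D$. Let $x^*$ denote the
adjugate of a matrix $x$. The reflections of $\H^3$ are the maps $xc$, where
$\det x>0$ and $x$ lies in
$$V=\{x\in M_2(\C):c(x)=x^*\}.$$
The circles of $x$ and $y$ are orthogonal if and only if $\tr(xy^*)=0$. Call a
circle \emph{rational} if its reflection lies in $\widehat\G$. Since $V$ is
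defined over $F$, rational circles are dense among the circles orthogonal to two
disjoint rational circles.

Choose an order $\O_0\subset A_0$ and put $\O=\O_0\otimes\O_k$. Let $S$ be a
finite set of primes of $F$. We always assume that $S$ contains the primes that
ramify in $k$, the primes at which $\O_0$ is not a matrix ring, and at least one
further prime. Let $\Lambda=\Lambda_S$ be the norm one group of the localization
$\O_S$, and let $\widehat\Lambda$ be the stabilizer of $\O_S$ in $\widehat\G$.
We suppress the centre $\pm1$ and regard $\Lambda$ as a subgroup of finite index
in $\widehat\Lambda$. Fix a torsion free normal subgroup $\Lambda^0$ of finite
index in $\widehat\Lambda$, contained in $\Lambda$.

The following facts can be found in \cite{PR}. Put $G=\SL(2,\C)$. Let $G'$ be
the product of the norm one groups of $A$ at the other infinite places of $k$
and at the places over $S$. As $A$ is a division algebra, $\Lambda$ is a
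cocompact lattice in $G\times G'$. By strong approximation its subgroups of
finite index are dense in $G$. Let $X$ be the product of the symmetric spaces
and trees of the factors of $G'$. This is a CAT(0) space, and $\widehat\Lambda$
acts properly and cocompactly on $\H^3\times X$. Fix a point $o\in X$ fixed by
$c$. Let $H=\SL(2,\R)$ and $H'$ be the subgroups of $G$ and $G'$ fixed by $c$.
Then $\Lambda$ meets $H\times H'$ in a cocompact lattice.

Let $D_0$ be the upper half-plane. A disc is \emph{standard} if it lies in
$\Lambda D_0$. Density of $\Lambda$ and compactness of
$\Lambda\backslash(G\times X)$ give the following.

\begin{lemma}\label{dense}
For each $\epsilon>0$ there is $C$ with this property. For all $g\in G$ and
$z\in X$ there is a standard disc $D$ such that $g^{-1}D$ is within $\epsilon$
of $D_0$ and $d(z,r_Dz)\le C$.\qed
\end{lemma}

We also need a quantitative version, in which $D$ is chosen at random. Fix a
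reflection $\iota$ with $\iota D_0=D_0$.

\begin{lemma}\label{round}
For each small $\zeta>0$ and each $y=(g,g')\in G\times G'$ there is a finitely
supported probability distribution $p(y,\cdot)$ on the standard discs, such
that:
\begin{enumerate}
\item $p(\gamma y,\gamma D)=p(y,D)$ for $\gamma\in\Lambda$;
\item if $p(y,D)\ne0$, then $g^{-1}D$ is within $\zeta$ of $D_0$, and $r_D$
moves $g'o$ by $O(\log(1/\zeta))$;
\item $p(y,D)=(1+O(\zeta))\,\psi(g^{-1}D)\,\psi'(g',D)$ for functions $\psi$ and
$\psi'$, with $\psi$ invariant under $\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a prime $\mathfrak p$ of $k$ over $S$ at which $A$ splits, and put
$K_{\mathfrak p}=\SL(2,\O_{k,\mathfrak p})$. Let $T_R$ be the
$K_{\mathfrak p}$-bi-invariant probability measure on the elements that move the
base vertex of the tree at $\mathfrak p$ by $2R$. We use the known spectral gap
for Hecke operators \cite{COU,Cl}: on the orthogonal complement of the constants
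in $L^2(\Lambda\backslash(G\times G'))$, the operator $T_R$ has norm
$O(e^{-\kappa R})$ for some $\kappa>0$.

Let $b$ be a symmetric probability density on $G$, invariant under conjugation
by $\iota$, of size $O(\zeta^{-6})$, and supported within a small multiple of
$\zeta$ of the identity. Let $b'$ be a fixed compactly supported, continuous,
symmetric, $K_{\mathfrak p}$-bi-invariant probability density on $G'$. Put
$\Psi=(b*b)\otimes(b'*T_R*b')$. The sum
$\sum_{\gamma\in\Lambda}\Psi(y^{-1}\gamma y_1)$ is the matrix coefficient of
$T_R$ between two periodized translates of $b\otimes b'$. These have integral
$1$ and $L^2$-norm $O(\zeta^{-3})$. Take $R$ to be a large multiple of
$\log(1/\zeta)$. The sum is then a constant times $1+O(\zeta)$, uniformly in $y$
and $y_1$.

Give the disc $\gamma D_0$ the weight
$\int_{H\times H'}\Psi(y^{-1}\gamma h)\,dh$. The total weight is the integral of
the above sum over $y_1$ in the compact quotient of $H\times H'$. So it too is a
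constant times $1+O(\zeta)$. Dividing by it defines $p$, and the three
properties follow from the form of $\Psi$.
\end{proof}

\subsection{Bodies}\label{bodies}
The \emph{edge} of two disjoint discs is the common perpendicular of their
planes. Three disjoint discs span a \emph{face}: the right-angled hexagon that
has their three edges as alternate sides. Four disjoint discs with no common
orthogonal circle span a truncated tetrahedron.

A \emph{body} is a complete hyperbolic 3-manifold with locally convex boundary
that is compact apart from finitely many quasi-Fuchsian ends. Its boundary must
consist of finitely many faces and of \emph{mirrors}, which are totally geodesic
and meet the faces at right angles. By convexity the universal cover of a body
embeds in $\H^3$, and its mirrors lie in the planes of disjoint discs.

Consider the points at infinity that lie outside these discs and whose nearest
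point in the body is on a face. Modulo the holonomy they form a compact surface
with circular boundary, the \emph{outer surface}. Nearest point projection
divides it into one hexagonal region for each face, and one sector for each
boundary edge. The angle of the sector is $\pi$ minus the dihedral angle.

For example, let $\Gamma$ be convex cocompact and torsion free. Take an
invariant union of components of its domain of discontinuity $\Omega$, and in it
a fine, generic, invariant net of small disjoint discs. The Delaunay
triangulation of the net gives the faces of a body with holonomy $\Gamma$.

A \emph{mesh of size $r$} on a surface is a finite graph with smooth edges that
cuts the surface into topological discs, and has bounded geometry at scale $r$.
This means that, after magnification by $1/r$, neighbourhoods of the
complementary regions range over a compact family of embedded graphs. A mesh
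meets the boundary only orthogonally, at univalent vertices. A surface whose own
geometry is bounded at scale $r$ has such a mesh, with
$O(\mathrm{area}/r^2)$ regions.

\subsection{Pieces}
\begin{definition}
A \emph{piece} is a convex cocompact subgroup $\Gamma\subset\Lambda^0$ whose
domain of discontinuity has more than two components, each with quasi-Fuchsian
stabilizer. An \emph{end} is a $\Gamma$-orbit of components. If $U$ is a
component and $\Delta$ is its stabilizer, the \emph{type} $e$ of the end is the
class of $(\Delta,U)$ under conjugation by $\widehat\Lambda\cap\G$. The
\emph{complementary} type $e'$ is that of $(\Delta,U')$, where $U'$ is the other
component for $\Delta$. Conjugation by $c$ gives a piece $\Gamma^c$ and a type
$e^c$.
\end{definition}

\begin{lemma}\label{glue}
Suppose the ends of pieces $\Gamma_1,\dots,\Gamma_r$ are matched in
complementary pairs. Then there is a closed oriented hyperbolic manifold $M$,
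possibly disconnected, with holonomy in $\G$, such that each $\Gamma_i$ lies in
the holonomy group of a component. The fundamental class of $M$ in $H_3(\G)$ is
that of the compact manifolds $(\H^3\cup\Omega_i)/\Gamma_i$ glued along their
boundaries.
\end{lemma}

\begin{proof}
Let $\omega_U(x)$ be the visual measure of $U$ from $x\in\H^3$. Then
$\omega_U+\omega_{U'}=1$, and the set where $1/4\le\omega_U\le3/4$ is compact
modulo $\Delta$. Since $\Omega_i$ has more than two components, there is
$\epsilon>0$ such that no point has $\omega_U\ge\frac12-\epsilon$ for two
different components $U$ of $\Omega_i$. Put
$$N_i=\{x:\omega_U(x)<\tfrac12+\epsilon\text{ for all components }U\text{ of }
\Omega_i\}.$$
The manifold $N_i/\Gamma_i$ contains disjoint collars
$\{|\omega_U-\frac12|<\epsilon\}/\Delta$, one for each end. The collars of
complementary ends are the same, with their two sides exchanged. Gluing along
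them gives a hyperbolic manifold. It is closed, because the set where all
$\omega_U\le\frac12$ lies within bounded distance of the convex hull.

By the minimum principle, every component of
$\{\omega_U<\frac12+\epsilon\}/\Delta$ contains the end at $U'$. So
$\{\omega_U<\frac12+\epsilon\}$ is connected. The complements of these sets are
disjoint and locally finite, and $\H^3$ is simply connected, so $N_i$ is
connected. Hence $N_i/\Gamma_i$ has holonomy $\Gamma_i$. The last statement
holds because a regular level set of $\omega_U$ in $\H^3/\Delta$ is homologous
to $U/\Delta$, and $H_3(\Delta)=0$.
\end{proof}

\section{Reduction to finitely many types of end}\label{necklaces}

A \emph{necklace} is a sequence of discs in which consecutive circles are
orthogonal and all other pairs of discs are disjoint. A cyclic necklace bounds a
right-angled polygon $Q$ on each side. The group $W_Q$ generated by its
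reflections is quasi-Fuchsian, and the translates of $Q$ fill one component of
its domain of discontinuity. If $W_Q\subset\widehat\Lambda$, this component and
$W_Q\cap\Lambda^0$ define the \emph{type of $Q$}.

\begin{lemma}\label{necklace}
Any set of primes $S_0$ can be enlarged to a finite set $S$ with the following
property. Let $D,D'$ be disjoint standard discs, joined by an arc in their
complement. Then $D$ and $D'$ are joined by a necklace whose intermediate discs
lie in any given neighbourhood of the arc, and whose reflections all lie in
$\widehat\Lambda_S$.
\end{lemma}

\begin{proof}
We first work with $S_0$. Let $C$ be given by Lemma \ref{dense} for a very small
absolute $\epsilon$. A \emph{link} consists of $g\in G$, $z\in X$ and two
standard discs, subject to two conditions. Both reflections move $z$ by at most
$C+1$. In the coordinate $g$, one disc has radius about $1$, the other has
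radius about $1$ or is nearly a half-plane, and they are separated at the origin
by a gap of width between $1/200$ and $1/50$.

For each link there is a rational circle orthogonal to both discs that lies, in
the coordinate $g$, within distance less than $1/3$ of the origin. This
condition is open in $g$, and links form a compact set modulo $\Lambda_{S_0}$.
So finitely many $\Lambda_{S_0}$-orbits of circles serve for all links. Choose
$S$ so that their reflections lie in $\widehat\Lambda_S$.

Suppose that $D,D'\in\Lambda_{S_0}D_0$. We may take the arc smooth and
orthogonal to both circles. String very small equal discs along it, with gaps of
about $1/100$ of their radius. Choose a path in $X$ from a fixed point of $r_D$
to a fixed point of $r_{D'}$. Assign successive points of the path to the discs,
at steps of at most $1/2$. Lemma \ref{dense} replaces the discs by standard
ones, so that each consecutive pair is a link. Inserting the circles chosen for
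these links gives the necklace.

For the general case we claim that $\Lambda_S$ is generated by $\Lambda_{S_0}$
and the stabilizer of $D_0$. At $p\in S-S_0$ the group $\SL(2,k\otimes F_p)$ is
generated by its integral points and $\SL(2,F_p)$, since conjugating integral
unipotents by diagonal matrices gives all elementary matrices. By strong
approximation, the subgroup generated by $\Lambda_{S_0}$ and the stabilizer is
therefore dense in the product of these groups. It contains every element of
$\Lambda_S$ that is integral at $S-S_0$, which proves the claim.

So there are families $\gamma_j\Lambda_{S_0}D_0$, with $0\le j\le n$ and
$\gamma_j\in\Lambda_S$, such that the first contains $D$, the last contains
$D'$, and consecutive families intersect. Each of these intersections is
invariant under a group commensurable with $\Lambda_{S_0}$, so it is dense in
the space of discs. Choose a small disc from each intersection, in order along
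the arc. Then apply the previous paragraph, translated by $\gamma_j$, between
consecutive ones.
\end{proof}

From now on $S$ has the property in Lemma \ref{necklace}.

\begin{proposition}\label{descent}
For each $a>1$ there are a finite set of types $\E(a)$ and a constant $C(a)$ as
follows. Let $K$ be a connected body with holonomy $\Gamma\subset\Lambda$,
standard mirrors, and $n$ faces whose edges have lengths in $[1/a,a]$. Let
$R\ge1$. Suppose each face $f$ of the universal cover is assigned a point
$z_f\in X$, equivariantly. Suppose that $z_f$ is moved at most $R$ by the three
reflections of $f$, and lies within $R$ of the points of the adjacent faces.

Then $\Gamma$ lies in a convex cocompact group $\Gamma^*\subset\widehat\Lambda$
that contains reflections. The ends of $\H^3/\Gamma^*$ are the quasi-Fuchsian
ends of $K$, with unchanged groups, and at most $C(a)R^2n$ polygons with types
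in $\E(a)$.
\end{proposition}

\begin{proof}
All bounds in this proof depend only on $a$. Give the outer surface the metric
of the surface at distance $1$ from $K$. It has area $O(n)$ and bounded
geometry, and it is locally bi-Lipschitz to the sphere in suitable M\"obius
charts.

The fixed set of $r_D$ in $X$ is convex, and it passes within $R$ of $z_f$ if
$D$ is a disc of $f$. Send each corner of a face to such a fixed point, extend
over the sides by geodesics, and cone to $z_f$. Composing with nearest point
projection gives an equivariant $O(R)$-Lipschitz map $z$ from the lifted outer
surface to $X$. It sends the boundary arcs on $\partial D$ to points fixed by
$r_D$.

Take a mesh of size $r$, a small multiple of $1/R$. It has $O(R^2n)$ regions. At
each interior vertex $v$ place a standard disc, of radius a small fixed multiple
of $r$, whose reflection moves $z(v)$ by a bounded amount (Lemma \ref{dense}).
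Each edge of the mesh now gives an arc between two standard discs. Record with
it a coordinate $g\in G$ that magnifies it to unit size, and a value of $z$ on
it. These data range over a compact set modulo $\Lambda$.

Lemma \ref{necklace} provides a necklace in a thin neighbourhood of the arc, and
the same necklace serves for all nearby data. So we can use finitely many
necklaces up to $\Lambda$. They cut the outer surface into right-angled
polygons. For each polygon, all the reflections in its sides move one point of
$\H^3\times X$ by a bounded amount. Hence only finitely many polygons occur up
to $\Lambda$.

The lifts of all these discs and of the mirrors are pairwise disjoint or
orthogonal. Their half-spaces therefore bound a $\Gamma$-invariant right-angled
polyhedron. Let $\Gamma^*$ be generated by $\Gamma$ and the reflections in its
sides. By Poincar\'e's theorem, the quotient of $\H^3\cup\Omega(\Gamma^*)$ by
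$\Gamma^*$ is the quotient by $\Gamma$ of this polyhedron, completed at
infinity. It is compact and has the stated ends.
\end{proof}

\section{Circle packings}\label{packings}

A \emph{chain} is a cyclic sequence of discs in which consecutive discs are
tangent and all other pairs are disjoint. Each of its two complementary regions
is called a \emph{gap}, and the discs are its \emph{sides}. A \emph{lining} of a
gap is a chain inside it that touches every side, such that the region between
the two chains consists of triangular gaps.

Every gap has a lining. Inscribe a small disc in each cusp. Along each side,
join the two inscribed discs by a row of much smaller equal discs tangent to
that side. By continuity their radius can be chosen so that the row fits
exactly. This construction persists under small changes of the gap.

We use two classical facts. By the Koebe--Andreev--Thurston theorem, every
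triangulation of the sphere is the tangency graph of a circle packing \cite{T}.
By the ring lemma \cite{RS}, a disc surrounded by boundedly many neighbours
forms with them a configuration in a compact family, up to M\"obius maps.

\begin{lemma}\label{pack}
Let $Q$ range over a compact family of gaps. There are constants $C$ and
$\theta<1$, and linings of the gaps $Q$ ranging over a compact family, as
follows. For each $Q$ and $n\ge1$ there is a packing of the sphere with only
triangular gaps, with at most $C^n$ discs and valence at most $C$, that contains
a chain within $C\theta^n$ of the lining of $Q$.
\end{lemma}

\begin{proof}
Any gap can be cut, by adding discs, into triangular gaps and gaps from a fixed
family $\mathcal K$ that is compact up to M\"obius maps. To do this, inscribe in
each cusp a disc of very small radius $\epsilon$, which cuts off a triangular
gap. The geometry of what remains is bounded at scale $\epsilon$, independently
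of the gap. Choose a mesh in it of size comparable to $\epsilon$, with the
remaining cusps inside complementary regions, and string tangent discs along the
mesh. Over a compact family of gaps the resulting configurations form a compact
family.

Let $P_0$ be the lining of $Q$, with its two gaps. Obtain $P_{j+1}$ from $P_j$
by lining each non-triangular gap and cutting up the gap inside the new lining
as above. Then $P_n$ has at most $C^n$ discs. Valences are bounded, because a
disc gains neighbours only in the step that creates it and in the next step.

Add a central vertex in each non-triangular gap of $P_n$. Let $P^*$ be the
packing of the resulting triangulation, and $P_j^*\subset P^*$ the part
corresponding to $P_j$. We show that $P_0^*$ is close to $P_0$ after a M\"obius
map.

Let $W_j$ be the group generated by the reflections in the discs of $P_j$. The
gaps of $P_n$ have bounded conformal moduli. So do the gaps of $P_n^*$, by the
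ring lemma applied to their central discs. Map the former to the latter by
uniformly quasiconformal maps that preserve the cusps and are conformal on
triangular gaps, and extend by reflection. By Marden's isomorphism theorem
\cite{Ma} this gives a uniformly quasiconformal map of the sphere that
conjugates $W_n$ to the reflection group of $P_n^*$. Let $\mu$ be its Beltrami
coefficient. The coefficients $t\mu$, for $0\le t\le1$, give a path in the
Teichm\"uller space of $W_0$. It suffices to show that its speed is
$O(\theta^n)$.

Fix $t$, and keep the same names for the deformed objects. Let $\nu$ be the
tangent Beltrami differential. It is bounded and $W_n$-invariant. Let $Z_j$ be
the space of integrable holomorphic quadratic differentials for $W_j$, with the
$L^1$-norm over the gaps of $P_j$. The speed is the supremum of the pairing of
$\nu$ with the unit ball of $Z_0$. The Poincar\'e series
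$\Theta\colon Z_j\to Z_{j+1}$ preserves the pairing with $\nu$, since the limit
sets have measure zero.

Every element of $Z_j$ vanishes on the triangular gaps of $P_j$. Consequently,
for $\phi\in Z_j$,
$$\|\Theta\phi\|\le\|\phi\|-\int_T|\phi|,$$
where $T$ is the union of the triangular gaps created in passing to $P_{j+1}$.
A non-triangular gap together with its subdivision ranges over a compact family,
also after our uniformly quasiconformal deformation. The differentials on such a
gap form a finite dimensional space, and a non-zero one cannot vanish on an open
set. Hence $\int_T|\phi|\ge(1-\theta)\|\phi\|$ for a uniform $\theta<1$. Thus
$\|\Theta^n\phi\|\le\theta^n\|\phi\|$, which bounds the speed.
\end{proof}

\section{A scissors congruence}\label{scissors}

Let $\Sigma$ be a compact oriented triangulated 3-manifold with fundamental
group $\pi$. Assign a disc to each vertex of $\widetilde\Sigma$, equivariantly
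for some homomorphism $\pi\to G$. We assume that discs of vertices at
combinatorial distance at most $4$ are disjoint, and that no four such discs
have a common orthogonal circle. If $\Sigma$ has boundary, we assume that the
triangles of each boundary component are the faces of a strictly convex body,
whose outer side agrees with the boundary orientation.

Each triangle $f$ spans a face. For each side $s=\pm$ of the plane of this face
we get a hexagonal region $Q(f,s)$, as in section \ref{bodies}. For an edge $e$,
normalize its two circles to be concentric. Each $Q(f,s)$ with $f\supset e$ has
a side that is a radial arc of the annulus between them. We call these arcs the
\emph{rays} of $e$. They are distinct, and they cut the annulus into
\emph{sectors}. A \emph{region} is a hexagonal region or one of these sectors.

Let $\tau$ be an edge, triangle or tetrahedron. The complement of the discs of
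$\tau$ is tiled by regions. For an edge the tiling consists of all its sectors.
For a triangle it consists of two hexagonal regions and some sectors, and for a
tetrahedron of four hexagonal regions and some sectors. Write $[\tau]$ for the
sum of these regions, in the free abelian group on the $\pi$-orbits of regions.
Likewise the outer surfaces belonging to the boundary components are tiled by
regions. Write $[\partial\Sigma]$ for their sum.

\begin{lemma}\label{dissect}
There are integers $a_\tau$, indexed by the edges, triangles and tetrahedra of
$\Sigma$, with $\sum a_\tau[\tau]=[\partial\Sigma]$. For a tetrahedron,
$a_\tau=\pm1$ according as the truncated tetrahedron is oriented like $\Sigma$
or not.
\end{lemma}

\begin{proof}
Give the tetrahedra the stated coefficients. Let $f$ be a triangle of a
tetrahedron $\tau$, and let $s$ be the side determined by its boundary
orientation. Then $a_\tau[\tau]$ contains $Q(f,s)$ or $-Q(f,-s)$, and these
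agree modulo $Q(f,+)+Q(f,-)$. Interior triangles occur with both orientations.
So we can choose the coefficients of the triangles to make all hexagonal regions
cancel in $\sum a_\tau[\tau]-[\partial\Sigma]$.

What remains at an edge $e$ is a combination of sectors, that is, a 1-chain on
the circle of radial directions. In each tiling, the union of the sectors at $e$
ends at the ray of $Q(f,s)$ exactly when $Q(f,s)$ occurs, and it then lies on
the other side of that ray. The coefficient of this ray in the boundary of the
1-chain is therefore, up to a fixed sign, the coefficient of $Q(f,s)$. That is
zero. So the 1-chain is a multiple of $[e]$, and we cancel it by the choice of
$a_e$.
\end{proof}

\section{Closing almost all ends}\label{closing}

\begin{proposition}\label{almost}
There is a finite set of types $\E_0$ with the following property. For every
piece $\Gamma$ and every $\epsilon>0$ there are an integer $m>0$ and a finite
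collection of pieces whose ends are:
\begin{itemize}
\item $m$ ends of type $e'$ and $m$ ends of type $(e')^c$, for each end $e$ of
$\Gamma$;
\item at most $\epsilon m$ further ends, all with types in $\E_0$.
\end{itemize}
\end{proposition}

The proof occupies this section. It has a parameter $n\to\infty$. Implied
constants may depend on $\Gamma$ but not on $n$.

\subsection{Cells}
Put $\Sigma=(\H^3\cup\Omega)/\Gamma$. Choose a fine generic invariant net of
discs in $\Omega$. Its faces triangulate $\partial\Sigma$. Extend this to a
triangulation of $\Sigma$, so fine that distinct vertices of $\widetilde\Sigma$
at distance at most $4$ are inequivalent under $\Gamma$. Give the interior
vertices further small disjoint generic discs in $\Omega$, equivariantly.

We are now in the setting of section \ref{scissors}. For an end $(\Delta,U)$ of
$\Gamma$, the net discs in $U$ define a body with holonomy $\Delta$. This body
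has one quasi-Fuchsian end, of the complementary type. We call the tiling of its
outer surface a \emph{collar tiling}.

A \emph{framed disc} is an element $y=(g,g')\in G\times G'$. Its disc is $gD_0$
and its \emph{mark} is $g'o\in X$. Frame the vertex discs equivariantly. Then
randomize the frames, independently for different $\Gamma$-orbits, each by Haar
measure on a small neighbourhood. The neighbourhoods are so small that the
combinatorics of the regions does not change.

Along each ray string a thin row of tangent discs, joining the two vertex discs.
Call the vertex discs and these ray discs \emph{large}. Each region is now a
gap, and the gaps range over a compact family. Apply Lemma \ref{pack} to each of
them. Keep the chain that approximates the lining, and the discs on its inner
side. Call these discs \emph{small}. The lining and the packing triangulate the
region, with the discs as vertices.

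Frame each new disc so that, in its frame, it and its neighbours lie in a
compact family. This is possible by the ring lemma. Copy the $G'$-component of
the frame from a vertex of the edge or triangle concerned. All choices are made
as measurable functions of the frames of the vertices that determine the ray or
region. We make them $(G\times G')$-equivariant, by choosing when the first of
these frames is the identity and then translating.

With $C$ and $\theta$ from Lemma \ref{pack}, put
$$N=C^n,\qquad\delta=\theta^{n/4},\qquad\eta=\delta N^{-2},\qquad\zeta=\eta^3.$$
To \emph{shrink} a framed disc by $t$ is to multiply $g$ on the right by the
translation of length $t$ along a fixed geodesic perpendicular to the plane of
$D_0$, into $D_0$. Shrink the large discs by $\delta^2$ and the small discs by
$\eta^2$. The error $C\theta^n$ in the linings is much smaller than $\delta^2$.
So each tiling, whether of a simplex or of a collar, becomes a triangulated
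family of disjoint discs. It has the following properties, where a collar is
counted modulo $\Delta$.
\begin{enumerate}
\item There are $O(1)$ edges that involve a large disc. We call them
\emph{coarse}. Their lengths are comparable to $\delta$. There are $O(N)$ other
edges, with lengths comparable to $\eta$.
\item The dihedral angle at an edge of length $u$ is between $0.9u$ and $O(u)$.
\end{enumerate}
For (1), note that shrinking one of two tangent discs by $t$ creates an edge of
length comparable to $\sqrt t$. For (2), make the two circles of the edge
concentric, with radii $1$ and $e^u$. The third discs of the two adjacent faces
have diameter $(1+o(1))u$ and are disjoint. They are $O(u)$ apart by the ring
lemma.

By (2) the faces bound a body, which we call a \emph{cell}. All of this persists
if each disc is moved by $\zeta$ in its frame. The \emph{width} of an angle
about an edge of length $u$ will mean the angle divided by $u$.

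Give each disc a name, consisting of the orbit of its vertex, ray or region and
an index. The three discs of a face have distinct names. \emph{Label} a face by
these names and, for each of its edges, by the number of coarse edges of the
face across that edge. The label depends only on the region containing the face.
Indeed, an edge either is interior to the region or joins two large discs, and
in the second case the face across it has three coarse edges.

\subsection{Balancing the faces}
For a simplex $\tau$ let $\lambda_\tau$ be the law of its random framed cell,
modulo $\Lambda$. The cell is an equivariant function of finitely many frames.
These belong to distinct $\Gamma$-orbits, so their joint law is Haar measure on
a bounded open subset $Y$ of a power of $G\times G'$. Apply the same function to
Haar measure on $(G\times G')Y$. Modulo $\Lambda$ this gives a measure
$\mu_\tau$ on framed cells. It is finite because $\Lambda$ is cocompact, and
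$\lambda_\tau$ is at most a constant multiple of it. Its mass and this constant
are independent of $n$.

Before dividing by $\Lambda$, replace every frame $(g,g')$ by
$(\iota g\iota,g')$. This gives a second measure $\overline\mu_\tau$, carried by
the mirror image cells. With the coefficients of Lemma \ref{dissect} and a large
constant $B$, the measure
$$\nu=\sum(\text{laws of the collar cells})+
\sum_\tau\bigl(B\mu_\tau+B\overline\mu_\tau-a_\tau\lambda_\tau\bigr)$$
is positive and has mass $O(1)$.

A measure on cells induces a measure on labelled framed faces, oriented by the
side on which the cell lies. By Lemma \ref{dissect}, the faces of the collar
cells cancel those of $\sum a_\tau\lambda_\tau$. So $\nu$ has the same face
measure as $B\sum(\mu_\tau+\overline\mu_\tau)$. This face measure comes from a
$(G\times G')$-invariant measure. For any reflection $r$ of $\H^3$, that measure
is also preserved by
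\begin{equation}\label{flip}
(g_i,g_i')\longmapsto(rg_i\iota,g_i'),\qquad i=1,2,3,
\end{equation}
together with reversal of the orientation.

Now replace each framed disc $y$ by a standard disc, drawn from $p(y,\cdot)$,
and keep its mark. The choices are independent, except that in a collar they are
$\Delta$-equivariant. Only finitely many cells arise up to $\Lambda$.

Fix a labelled triple of standard discs $D_1,D_2,D_3$ and a set of triples of
marks. The weight of this face with a given orientation is the integral of
$\prod p(y_i,D_i)$ against the invariant measure, over the frames with that
orientation and those marks. Let $r$ be the reflection in the plane of the face.
It preserves each $D_i$. So \eqref{flip} preserves the factors $\psi$ and
$\psi'$ of Lemma \ref{round}(3), as well as the marks. Hence \emph{the two
orientations have the same weight, up to a factor $1+O(\zeta)$}.

For one triple in each $\Lambda$-orbit, partition the possible marks into
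finitely many sets of diameter at most $\eta^2$. Approximate the weights of the
cells by rational numbers and clear denominators. We obtain a collection of
$O(m)$ cells with standard mirrors, containing exactly $m$ collar cells for each
end of $\Gamma$. All but $O(mN\zeta)$ of their faces can be paired by elements
of $\Lambda$. Paired faces have the same discs, the same label, opposite
orientations, and marks within $\eta^2$ of each other. Glue the cells along the
paired faces.

\subsection{Closing the edges}
The gluing arranges the edges of the cells into paths and cycles, which we call
\emph{strands}. Along a strand the cells wind about one edge, possibly many
times. We shall rearrange them to make the angle exactly $2\pi$.

Pass to a finite cover of the dual graph with very large girth, increasing $m$
accordingly. Then unglue one face in each cyclic strand. There are still only
$O(mN\zeta)$ unglued faces, and now every strand is a path. In particular there
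are $O(mN\zeta)$ strands. The three strands through a face are distinct, since
names are constant along a strand.

Put $\ell=\lceil\delta^{-1/2}\rceil$ for a coarse strand and
$\ell=\lceil\eta^{-1/2}\rceil$ for any other. Cut every $\ell$-th face along
each strand. Take one copy of the complex for each choice of the offsets of
these cuts. The counts below are averages per copy.

The proportion of copies in which a glued face is cut depends only on its number
of coarse edges. It is $O(\sqrt\delta)$ if the face has a coarse edge, and
$O(\sqrt\eta)$ otherwise. So the number of cut faces is
$$O(m\sqrt\delta+mN\sqrt\eta)=O(m\sqrt\delta).$$
The cuts divide each strand into \emph{arcs}. If the edge has length $u$, an arc
has total angle $O(\sqrt u)$.

Let $f_0,\dots,f_s$ be the successive faces of a strand. Because labels agree
under the gluing, $f_{i-1}$ and $f_{i+1}$ have the same number of coarse edges.
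So for $1\le i\le s-7$ the faces $f_i$ and $f_{i+6}$ are cut in equally many
copies. Match the arcs that end at $f_i$, over all copies, bijectively with the
arcs that begin at $f_{i+6}$. This links the arcs into sequences, at most seven
per strand and copy.

Develop each sequence about its edge, in the position it has in the strand.
Consecutive arcs are then separated by an \emph{opening} of width between $5$
and $O(1)$. Divide the sequence into consecutive \emph{rounds}. Each round is as
long as possible, subject to leaving a final opening of width at least $5$ in a
full turn. Place the arcs of each round about a common edge. Thus each round
fills one turn, apart from its openings.

We estimate the total width of all the openings.
\begin{itemize}
\item The openings between consecutive arcs contribute $O(1)$ per cut face, so
$O(m\sqrt\delta)$ in all.
\item Consider a round that is not last in its sequence. Its final opening has
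width $O(u^{-1/2})$, and it contains at least a constant times $1/u$ cell edges.
These final openings contribute $O(\sqrt u)$ per cell edge, so again
$O(m\sqrt\delta)$.
\item The last rounds contribute $O(1/\eta)$ each, so $O(mN\zeta/\eta)$ in all.
\end{itemize}
The total width is therefore $O(m\sqrt\delta)$.

It remains to fill the openings. Call a face of a cell \emph{free} if it is cut
or unglued. For each free face take the disc tangent to its three discs on the
side away from the cell. In each opening, two of these discs lie at width about
$1$ from the two ends. Between them insert further discs tangent to the two
discs of the edge, with consecutive ones at width between $2$ and $5$. Shrink
all these new discs by a small absolute constant $t$.

A round, with the openings between its arcs, runs through $O(1/\eta)$ faces of
its strand. So the marks of the two discs of its edge vary by at most $1$. Also,
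the marks of adjacent discs in a cell are $O(1)$ apart. By Lemma \ref{dense} we
can replace the new discs by standard discs, with error much smaller than $t$,
whose reflections move these marks by $O(1)$.

To each free face attach the truncated tetrahedron spanned by the face and its
new disc. Fill each opening with the truncated tetrahedra spanned by the edge
and two consecutive new discs. Every old edge is now interior, with total angle
$2\pi$ and trivial holonomy. A boundary edge between two new discs lies in one
tetrahedron. A boundary edge between a new disc and an old one lies in at most
three, each with angle $O(\sqrt t)$. So the boundary is locally convex, and we
have a union of bodies with holonomy in $\Lambda$ and standard mirrors.

These bodies have $O(m\sqrt\delta)$ faces. For large $n$ the lengths of their
boundary edges lie in $[1/a,a]$, for an absolute constant $a$. Assign to each
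face a mark of the edge of its round. By Lemma \ref{round}(2), Proposition
\ref{descent} applies with $R=O(\log(1/\zeta))=O(n)$. It gives groups
$\Gamma^*$ that have, in total, $m$ ends of type $e'$ for each end $e$ of
$\Gamma$, and $O(mn^2\sqrt\delta)$ polygons with types in $\E(a)$. Here
$n^2\sqrt\delta\to0$.

Each $\Gamma^*\cap\Lambda^0$ is a piece. Let $d$ be its index in $\Gamma^*$. A
polygon lifts to at most $d$ ends. An end of type $e'$ has its group in the
normal subgroup $\Lambda^0$, so it lifts to $d$ ends. As $\Gamma^*$ contains a
reflection, half of these have type $e'$ and half have type $(e')^c$. Take each
piece with multiplicity proportional to $1/d$. This proves Proposition
\ref{almost}, with $\E_0=\E(a)\cup\E(a)^c$.\qed

\section{Completion of the proofs of Theorems \ref{realize} and
\ref{embed}}\label{completion}

\begin{theorem}\label{exact}
Every finite collection of pieces is part of a finite collection of pieces whose
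ends can be matched in complementary pairs.
\end{theorem}

\begin{proof}
Let $\E$ be a finite set of types that contains $\E_0$ and the ends of the given
pieces, and is closed under $e\mapsto e'$ and $e\mapsto e^c$. Form the real
vector space generated by $\E$ with the relations $e+e'=0$. For a piece $\Gamma$
with ends in $\E$, let $\partial\Gamma$ be the sum of its ends. Let $\mathcal C$
be the convex cone generated by all these vectors.

By Proposition \ref{almost}, $-\partial\Gamma-\partial\Gamma^c$ lies in the
closure of $\mathcal C$. Adding $\partial\Gamma^c$ shows that $-\partial\Gamma$
does too. So the closure of $\mathcal C$ is a linear subspace. In finite
dimensions, a convex set that is dense in a subspace equals that subspace. Hence
$\mathcal C=-\mathcal C$. The generators are rational, so every rational point
of $\mathcal C$ is a non-negative rational combination of them.

A multiple of the given collection can therefore be completed to one whose ends
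sum to zero. After doubling it, to deal with the types that satisfy $e=e'$, its
ends can be matched.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
The group $\Gamma$ is finitely generated, so we may choose $S$ with
$\Gamma\subset\widehat\Lambda$. Replace $\Gamma$ by $\Gamma\cap\Lambda^0$. If
$\Omega$ is empty we are done. Otherwise a fine net of standard discs in
$\Omega$ gives a body with holonomy $\Gamma$. Proposition \ref{descent} applies
to it for some $a$ and $R$. So $\Gamma$ lies in the piece
$\Gamma^*\cap\Lambda^0$. Now apply Theorem \ref{exact} and Lemma \ref{glue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
By weak approximation there is a Schottky group in the norm one group of $A$,
with a generator $\gamma$ such that $\tr(\gamma)^2$ has distinct images under
all embeddings of $k$. Its invariant trace field is $k$. The invariant trace
field of a finitely generated non-elementary group does not change on passing to
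finite index \cite[Chapter 3]{MR}. So the lattice given by Theorem \ref{embed},
which we may take torsion free, has invariant trace field containing $k$. As the
lattice lies in $A^*/k^*$, this field is $k$ and the invariant quaternion
algebra is $A$.
\end{proof}

\section{Prescribing the Bloch invariant}\label{bloch}

Let $\Sigma$ be a closed oriented 3-manifold and $\rho\colon\pi_1\Sigma\to\G$ a
homomorphism. For each of the $r_2$ complex places of $k$ choose an embedding
$\sigma$, and let $\vol_\sigma(\rho)$ be the volume of the representation
$\sigma\circ\rho$. If $M$ is closed and hyperbolic with holonomy in $\G$, then
$k(M)\subset k$, and $(\vol_\sigma(M))_\sigma$ is the Borel regulator of
$\beta(M)\in\B(k)\otimes\Q$. By Borel's theorem this regulator identifies
$\B(k)\otimes\R$ with $\R^{r_2}$ (see \cite[Sections 4 and 9]{NY}). So we must
show that these vectors span $\R^{r_2}$.

A torsion free subgroup of finite index in the norm one group of $\O$ acts
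cocompactly on a product of hyperbolic spaces and planes. The volume forms of
the $r_2$ three-dimensional factors are harmonic on the quotient, so they are
independent in cohomology. Every three-dimensional homology class is represented
by a closed manifold. Hence the vectors $(\vol_\sigma(\rho))_\sigma$ span
$\R^{r_2}$, as $\rho$ ranges over homomorphisms to the norm one group of $A$.
Theorem \ref{span} thus follows from the next result.

\begin{proposition}\label{difference}
For every such $(\Sigma,\rho)$ there are closed hyperbolic manifolds $M_+$ and
$M_-$, possibly disconnected and with holonomy in $\G$, and an integer $m>0$,
such that $\vol_\sigma(M_+)-\vol_\sigma(M_-)=m\vol_\sigma(\rho)$ for all
$\sigma$.
\end{proposition}

\begin{proof}
We build reflection groups from Lemma \ref{dissect}, and deform their rotation
subgroups slightly so that they carry $\rho$.

\smallbreak\noindent{\bf The reflection groups.}
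Repeated regular subdivision gives arbitrarily fine triangulations of $\Sigma$
with bounded valence. Colour the vertices with a bounded number of colours, so
that vertices at distance at most $4$ have different colours. Fix disjoint
generic discs, one for each colour. This puts us in the setting of section
\ref{scissors}, with the trivial homomorphism. So $\sum a_\tau[\tau]=0$.

Cover each ray by a thin necklace $E_0,\dots,E_{2l}$ joining its two vertex
discs. Take the discs of even index disjoint and nearly tangent, and centre all
the intermediate discs on the ray. Choose the necklace in terms of the colours
only. Each region becomes a right-angled polygon. For each $\tau$, the discs of
its tiling generate a convex cocompact right-angled reflection group $W_\tau$,
whose ends are these polygons. Only finitely many such groups occur, however
fine the triangulation. Let $W_\tau^+$ be the orientation preserving subgroup.

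\smallbreak\noindent{\bf The deformation.}
Index the vertex discs and necklace discs on $\widetilde\Sigma$ by $i$. Write
the reflection in disc $i$ as $r_i=x_i^0c$, with $x_i^0\in V$ of determinant
$1$. Let $v_i$ be a vertex of the simplex to which the disc belongs. Since $G$
is 2-connected, there is a continuous $\rho$-equivariant map
$\Phi\colon\widetilde\Sigma\to G$. Choose $x_i\in A^*$ so that
$$x_{\gamma i}=\rho(\gamma)x_i,\qquad\Phi(v_i)^{-1}x_i\text{ is close to }x_i^0,
\qquad\tr(x_ix_j^*)=0\text{ if circles }i,j\text{ cross}.$$
To do so, first choose $x_i$ for the discs of even index, by density of $A$ in
$M_2(\C)$. A disc of odd index is then subject to two independent $k$-linear
conditions. These have solutions close to the required value, because $\Phi$ is
nearly constant on nearby vertices when the triangulation is fine.

The rule $r_ir_j\mapsto x_ix_j^{-1}$ defines a homomorphism
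$\rho_\tau\colon W_\tau^+\to\G$. Up to conjugation by a value of $\Phi$, it is
as close as we like to the inclusion. By Marden's stability theorem \cite{Ma} it
is then a quasiconformal deformation of the inclusion, with convex cocompact
image. Its end at a region $Q$ depends only on the $x_i$ belonging to $Q$.

Choose $S$ so that $\widehat\Lambda$ contains all these images and the image of
$\rho$. Then $\rho_\tau(W_\tau^+)\cap\Lambda^0$ is a piece, of some index
$d_\tau$. Let $d$ be a common multiple of the $d_\tau$. Take $|a_\tau|d/d_\tau$
copies of this piece. Let $N_+$ consist of those with $a_\tau>0$, and $N_-$ of
those with $a_\tau<0$.

Since $\sum a_\tau[\tau]=0$, the ends of $N_+$ correspond bijectively to those
of $N_-$. Corresponding ends have the same type and cover the same region. By
Theorem \ref{exact} and Lemma \ref{glue}, $N_+$ is part of a closed hyperbolic
manifold $M_+$. Replacing $N_+$ by $N_-$ gives another one, $M_-$. We claim that
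the proposition holds with $m=d$.

\smallbreak\noindent{\bf The volumes.}
Fix $\sigma$. Let $\Pi_\tau$ be the fundamental chamber of $W_\tau$, completed
by its polygons at infinity. The orbifold of $W_\tau^+$ is the double of
$\Pi_\tau$ along its mirrors. So an equivariant map for $\sigma\circ\rho_\tau$
amounts to a pair of maps $f,f'\colon\Pi_\tau\to\H^3$ with $f=\sigma(x_i)f'$ on
mirror $i$. Its volume is
$$v_\tau=\int_{\Pi_\tau}(f^*\vol-f'^*\vol).$$

Nearest point projection divides $\Pi_\tau$ into a core and one column over each
region. The core is the edge, face or truncated tetrahedron spanned by the discs
of $\tau$. Adjacent columns meet along walls, one for each ray. Fix a point
$q\in\H^3$. On the core put $f'=q$. Let $f$ collapse the mirror of each vertex
$i$ to $\sigma(x_i)q$, and map the resulting simplex onto the geodesic simplex
with these vertices.

Extend the maps first over the walls and then over the columns. This is possible
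because the condition on $(f,f')$ imposed by one mirror, or by two crossing
mirrors, defines a non-empty convex subset of $\H^3\times\H^3$. Make each
extension depend only on the ray or region, equivariantly under $\pi_1\Sigma$.

The maps now agree on corresponding ends of $N_+$ and $N_-$. By Lemma
\ref{glue},
$$\vol_\sigma(M_+)-\vol_\sigma(M_-)=d\sum a_\tau v_\tau.$$
The columns cancel in this sum, because $\sum a_\tau[\tau]=0$. The cores of
edges and triangles contribute nothing. What remains is the sum, over the
tetrahedra of $\Sigma$, of the oriented volumes of the geodesic simplices with
vertices $\sigma(x_i)q$. Since $i\mapsto\sigma(x_i)q$ is equivariant for
$\sigma\circ\rho$, this sum is $\vol_\sigma(\rho)$.
\end{proof}

\section{Examples}

\begin{example}
Theorems \ref{span} and \ref{realize} apply to every non-real Galois number
field, to every CM field, and to $F(\sqrt{-1})$ for every number field
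$F\subset\R$. For a root of unity $e^{2i\alpha}\ne1$, the class
$[e^{2i\alpha}]$ lies in the rational Bloch group of a cyclotomic field, and its
volume is twice the value of the Lobachevsky function at $\alpha$. So every
value of that function at a rational multiple of $\pi$ is a rational combination
of volumes of closed hyperbolic 3-manifolds.
\end{example}

\begin{example}
The complex volume of a boundary-unipotent representation of a 3-manifold group
in $\SL(n,\C)$ is constant on components of the representation variety. For a
representation defined over a number field it is, modulo $i\pi^2\Q$, the
regulator of a class in the Bloch group of that field \cite{GTZ}. Every
component has an algebraic point. By Theorem \ref{span} and
\cite[Theorem 1.3]{NY}, every such complex volume is therefore a rational
combination of complex volumes of closed hyperbolic 3-manifolds, modulo
$i\pi^2\Q$. This is Conjecture 1.16 of \cite{GTZ} for $\SL(n,\C)$, with rational
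coefficients in place of integers.
\end{example}

\begin{example}
Neumann and Yang \cite[Section 9]{NY} studied the quartic field defined by
$x^4+x^2-x+1$. Its Galois closure has degree $24$ and a Bloch group of rank
$12$, of which their manifolds span a subgroup of rank $5$. By Theorem
\ref{span}, closed manifolds with invariant trace field in the Galois closure
attain the full rank $12$. The quartic field itself is not stable under
conjugation in any embedding, so our theorems do not apply to it directly.
\end{example}

\end{document}
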